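\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\RZ}{R_{\rm Z}}
\newcommand{\RBZ}{R_{\rm BZ}}

\title{\bf Explicit Binary Codes List Decodable Beyond\\ the Blokh--Zyablov Bound at Every Radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $0<\rho<1/2$ we construct explicit binary codes, of rate strictly above the Blokh--Zyablov bound, that can be list decoded from a fraction $\rho$ of worst-case errors in deterministic polynomial time with lists of constant size. Passing this bound is a challenge posed by Guruswami and Rudra in their work on folded Reed--Solomon codes. For $\rho\ge 0.08$ a simpler construction attains any rate below twice the Zyablov bound. At $\rho=0.1$, for example, this raises the rate from $0.252$ to $0.284$. We do not reach capacity, and when $\rho$ is large our margin over the Blokh--Zyablov bound is very small.

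The codes are concatenated, and the gain comes from inner blocks that are too noisy to be decoded to a short list. We give algebraic-geometric outer codes that can use a block as soon as it reveals half of the bits of its symbol. We also give folded outer codes of low rate for which a vanishing fraction of the bits is enough. Both are decoded by interpolation with hidden derivatives.
\end{abstract}

\section{Introduction}

\subsection{Background on Binary List Decoding}

A code is \emph{list decodable} from a fraction $\rho$ of errors if every Hamming ball of relative radius $\rho$ contains few codewords. A list decoder must find them all. Over large alphabets, Guruswami and Rudra~\cite{GR08} showed that folded Reed--Solomon codes attain the best possible rate with a polynomial-time decoder. Over the binary alphabet the best possible rate is $1-H(\rho)$, where $H$ is the binary entropy function, and no efficient decoder is known to approach it~\cite{KR26}.

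Write $\omega(x)=H^{-1}(1-x)\in[0,1/2]$ for the radius tolerated by a random code of rate $x$. Concatenating a folded Reed--Solomon code with such an inner code gives the \emph{Zyablov bound}~\cite[Theorem 5.2]{GR08}. Using many outer codes and one nested inner code gives the \emph{Blokh--Zyablov bound}~\cite{BZ82,GR09}. These bounds are
\[
\RZ(\rho)=\max_{0\le x\le 1-H(\rho)} x\Bigl(1-\frac{\rho}{\omega(x)}\Bigr),
\qquad
\RBZ(\rho)=\int_0^{1-H(\rho)}\Bigl(1-\frac{\rho}{\omega(x)}\Bigr)\,dx .
\]
The final paragraph of~\cite{GR08} asks for explicit, efficiently decodable codes that reach capacity, or at least improve substantially on $\RBZ$. It suggests passing soft information from the inner decoders to the outer one. For very small $\rho$, subfield subcodes of algebraic-geometric codes already do better than $\RBZ$~\cite{KT89}. Outside that regime we know of no published polynomial-time decoder that does.

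\subsection{Our Results}

We call a family of codes \emph{explicit} if it contains arbitrarily long codes, each of which can be constructed and encoded in deterministic time polynomial in its length.

\begin{theorem}\label{thm:main}
For every $0<\rho<1/2$ there are $R>\RBZ(\rho)$ and an explicit family of binary codes of rate at least $R$ that can be list decoded from a fraction $\rho$ of errors in deterministic polynomial time. The list size depends only on $\rho$.
\end{theorem}

\begin{theorem}\label{thm:double}
Let $0.08\le\rho<1/2$ and $R<2\RZ(\rho)$. There is an explicit family of binary codes of rate at least $R$ that can be list decoded from a fraction $\rho$ of errors in deterministic polynomial time. The list size depends only on $\rho$ and $R$.
\end{theorem}

Theorem~\ref{thm:double} doubles the rate of the binary codes of~\cite{GR08}, still with a single outer code. Some rounded values follow.
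\begin{center}
\begin{tabular}{c|cccc}
$\rho$ & Zyablov & Blokh--Zyablov & Theorem~\ref{thm:double} & capacity\\ \hline
$0.08$ & $0.183$ & $0.315$ & $0.366$ & $0.598$\\
$0.10$ & $0.142$ & $0.252$ & $0.284$ & $0.531$\\
$0.15$ & $0.077$ & $0.145$ & $0.154$ & $0.390$\\
$0.20$ & $0.041$ & $0.081$ & $0.083$ & $0.278$
\end{tabular}
\end{center}
For $\rho$ near $1/2$, twice the Zyablov bound is less than $\RBZ$, and Theorem~\ref{thm:main} needs a further idea. Its content is qualitative: there is no radius at which $\RBZ$ is the limit of efficient decoding. The margin that we prove is minute, and binary capacity remains open. Our codes are nonlinear, and the exponents in the running times depend on $\rho$ and $R$.

\subsection{Bibliographic Remarks}

Interpolating in derivatives of the message that the decoder never receives is the \emph{hidden derivative} method of Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26}. They used it to decode Reed--Solomon codes over prime fields up to capacity; see also~\cite{Jer26,HKS26}. Our local substitution, the weighting of derivatives by their order, and the count by simplex volumes follow their work. The method has been applied to growing input lists in~\cite{Ngu26,WY26}. For concatenation we need it over a field of constant size, with lists whose size is a fixed power of the alphabet size, and we need that power exactly. Converting soft information into multiplicities is due to Guruswami and Sudan~\cite{GS99} and Koetter and Vardy~\cite{KV03}. Guruswami and Xing~\cite{GX12} introduced folding on the Garcia--Stichtenoth tower.

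Kopparty~\cite{Kop15} solved the differential equations that arise in large characteristic. In constant characteristic they can have exponentially many solutions, so we pass to a subcode. It combines a small variety-evasive set, in the sense of Dvir, Koll\'ar and Lovett~\cite{DKL14}, with a list-recoverable code. Brakensiek et al.~\cite{BCC26} used this kind of composition for subspace-evasive sets. The use of limited independence to find the small set follows~\cite{GW13}.

\subsection{Organization}

Section~\ref{sec:codes} describes the outer codes. Section~\ref{sec:decode} gives the interpolation and root-finding steps, and Section~\ref{sec:soft} derives two soft decoders from them. Section~\ref{sec:binary} proves Theorems~\ref{thm:double} and~\ref{thm:main}. Throughout, $\log$ has base $2$. Polynomial time and $O(1)$ refer to the degree $u$ defined below, with all other parameters fixed.

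\section{The Outer Codes}\label{sec:codes}

\subsection{Function fields}

Let $p$ be an odd prime and $q=p^2$. We use~\cite{StiBook} for standard facts about function fields.

\begin{definition}
A function field $F$ with full constant field $\F_q$, together with an element $z\in F$, is \emph{admissible of degree $u$} if:
\begin{itemize}
\item $F/\F_q(z)$ is separable of degree $u$;
\item the places $z=\beta$ with $\beta\in\F_p^*$ split completely;
\item only $z=0$ and $z=\infty$ ramify, and a place with ramification index $e$ has different exponent $2(e-1)$.
\end{itemize}
\end{definition}

The Hurwitz formula gives genus $g\le u$. Let $\cP$ be the set of the $n=(p-1)u$ rational places with $z\in\F_p^*$. Let $Z_0$ and $Z_\infty$ be the zero and pole divisors of $z$. Both have degree $u$.

\begin{fact}[\cite{GS96}; {\cite[Theorem 1.7 and Section 2]{Sti06}}]\label{fact:tower}
Let $x_{i+1}^p+x_{i+1}=x_i^p/(x_i^{p-1}+1)$ and $z=x_0^p+x_0$.
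\begin{enumerate}
\item[(a)] The field $\F_q(x_0,\dots,x_j)$ is admissible of degree $p^{j+1}$.
\item[(b)] The Galois closures of these fields over $\F_q(z^{p-1})$ form an infinite tower of admissible fields. Each is Galois over $\F_q(z)$, and its Galois group is a $p$-group.
\end{enumerate}
\end{fact}

We use the standard algorithms for function fields, which are deterministic in fixed characteristic. The fields above and their automorphisms are obtained in time polynomial in $u$ by factoring and adjoining roots one at a time. Arithmetic, derivatives, $p$th roots, places of degree $O(\log u)$, local expansions and Riemann--Roch spaces can also be computed in polynomial time~\cite{Hess02}.

\begin{lemma}\label{lem:aut}
For every power $r$ of $p$, all but finitely many fields in Fact~\ref{fact:tower}(b) have an automorphism of order $r$ over $\F_q(z)$.
\end{lemma}
\begin{proof}
Let $B_a$ count the places of degree $a$. The generalized Drinfeld--Vl\u{a}du\c{t} bound~\cite{Tsf92} says that, for fixed $A$ and $g\to\infty$,
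\[
\limsup\ \frac1g\sum_{a\le A}\frac{aB_a}{q^{a/2}-1}\le 1 .
\]
The places in $\cP$ already contribute at least $1$. Fix $\gamma\in\F_q\setminus\F_p$. The place $z=\gamma$ is unramified, and its residue degree $a$ is nondecreasing along the tower. If $a$ were eventually constant, the $u/a$ places above it would contribute a further $1/(q^{a/2}-1)$, a contradiction. So $a\to\infty$. The decomposition group at this place is a cyclic $p$-group of order $a$.
\end{proof}

From now on $F$ is admissible and $\sigma$ is an automorphism of $F/\F_q(z)$ whose order $r$ is a power of $p$. We allow $r=1$. Since the places in $\cP$ split completely, $\sigma$ permutes them in orbits of size $r$. Let $D=d/dz$. It commutes with $\sigma$. Also $D^p=0$, because $D^p$ is a derivation that kills $z$.

\begin{lemma}\label{lem:deriv}
\begin{enumerate}
\item[(a)] If $f\in\cL(cZ_\infty)$, then $D^j\sigma^if\in\cL(cZ_\infty+2jZ_0)$.
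\item[(b)] Let $P\in\cP$, $T=z-z(P)$ and $d<p$. If $f$ is regular at $P$, then
\[
\sum_{j=0}^d\frac{(-T)^j}{j!}D^jf\equiv f(P)\pmod{T^{d+1}} .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The differential $dz$ has valuation $2e-2$ at a zero of $z$ of order $e$, valuation $-2$ at a pole of $z$, and valuation $0$ elsewhere. So $D$ lowers valuations by less than $2e$ at the zeros, raises them at the poles, and creates no other poles.

(b) Write $f=\sum_a f_aT^a$. The coefficient of $T^a$ on the left is $f_a\sum_{j\le d}(-1)^j\binom aj$, which is zero for $1\le a\le d$.
\end{proof}

\subsection{Description of the codes}

A message is a function $f$ in a set $\cM\subseteq\cL(cZ_\infty)$, which we construct in Section~\ref{sec:root}. The \emph{unfolded} code lists the values $f(P)$ for $P\in\cP$. The \emph{window} of length $s$ at $P$ is
\[
f|_P=\bigl(f(P),(\sigma f)(P),\dots,(\sigma^{s-1}f)(P)\bigr)\in\F_q^s .
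\]
It consists of the values of $f$ at $s$ consecutive places of an orbit. The \emph{folded} code selects $M$ disjoint blocks, each made of $b$ consecutive places of an orbit. It treats the values of $f$ on a block as one symbol of $\F_q^b$.

\subsection{Why might long lists help?}

This subsection is informal. Suppose that a symbol of one outer code occupies the inner rates between $y$ and $y+\delta$, and that the rates below $y$ carry other outer codes, which are decoded later. An inner block with a fraction $e$ of errors reveals a fraction $(1-H(e)-y)/\delta$ of the bits of this symbol. Suppose that the outer decoder can use the block once this fraction exceeds $\tau$. To spoil a block the adversary must then spend $\omega(y+\tau\delta)$ on it. So we may hope that this outer code contributes rate
\[
\delta\Bigl(1-\frac{\rho}{\omega(y+\tau\delta)}\Bigr).
\]
Short lists correspond to $\tau=1$. Summing over many thin layers gives the integral $\RBZ$.

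Our first decoder has $\tau=1/2$. With $y=0$ this doubles the Zyablov bound. However, $\tau=1/2$ is only the midpoint rule for the same integral. It gains nothing when the integrand is convex, as it is for $\rho$ near $1/2$.

Our second decoder has $\tau=O(1/\log(1/\eta))$, but only for outer rate about $\eta$. That suffices, because the integrand vanishes at its upper limit. The last $O(\eta)$ of the range contributes $O(\eta^2)$ to the integral. We replace it by one layer of thickness about $\eta/\tau$, which contributes about $\eta^2\log(1/\eta)$.

\section{Interpolation Based Decoding}\label{sec:decode}

We use variables $Y_{i,j}$ indexed by $\Omega=\{0,\dots,r-1\}\times\{0,\dots,p-1\}$. For $Q\in F[Y]$ and $f\in F$, let $Q[f]\in F$ be the result of substituting $Y_{i,j}=D^j\sigma^if$.

\subsection{Interpolation step}

Let $h_d=1+\frac12+\dots+\frac1d$.

\begin{lemma}\label{lem:interp}
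Let $1\le s\le r$, $1\le d<p$ and $\Lambda\ge1$ be integers, and let $0<\theta\le1$. Let $w(P,v)$ be nonnegative integers, for $P\in\cP$ and $v\in\F_q^s$, such that for every $P$,
\begin{equation}\label{eq:budget}
\sum_{v:\,w(P,v)>0}\left(\frac{8\,(1+w(P,v))^2\,e^{w(P,v)}}{\Lambda d}\right)^{s}\le\frac{\theta d}{2p}.
\end{equation}
In polynomial time one can find a nonzero $Q\in F[Y_{i,j}:i<s,\ j\le d]$ of degree at most $sd^2(\Lambda+d)$, whose coefficients have $O(u)$ poles, such that $Q[f]=0$ for every $f\in\cL(cZ_\infty)$ with
\begin{equation}\label{eq:score}
\sum_{P\in\cP}w(P,f|_P)>\Bigl(\bigl(\Lambda+(1+\theta)h_d\bigr)c+4d\Bigr)u .
\end{equation}
\end{lemma}

\begin{proof}
Put $\mu=d^2$ and $W=sd\mu$. Call the $sd$ variables $Y_{i,j}$ with $i<s$ and $1\le j\le d$ \emph{hidden}, and give $Y_{i,j}$ weight $j$. Let $V$ be the volume of the simplex of nonnegative real exponent vectors of weight at most $W$.

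\emph{Counting hidden monomials.} At a uniform point of this simplex, the exponent of $Y_{i,j}$ has mean $W/((sd+1)j)\le\mu/j$. By Markov's inequality, the exponents sum to at most $(1+\theta)s\mu h_d$ on a fraction at least $\theta/2$ of the simplex. Rounding down, we obtain at least $\theta V/2$ hidden monomials of weight at most $W$ and degree at most $(1+\theta)s\mu h_d$. Call these \emph{allowed}. In the other direction, attaching a unit cube to each lattice point shows that the number of hidden monomials of weight at most $W+m$ is at most
\begin{equation}\label{eq:growth}
V\Bigl(1+\frac{m+sd^2}{W}\Bigr)^{sd}\le V e^{m/\mu+s}.
\end{equation}

\emph{Unknowns.} Each monomial of $Q$ is the product of an allowed monomial and a monomial in the $Y_{i,0}$ with all exponents less than $\Lambda\mu$. Its coefficient lies in $\cL((W+1)Z_\infty)$, a space of dimension more than $Wu$. The number of unknowns over $\F_q$ therefore exceeds
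\[
U=Wu\,(\Lambda\mu)^s\,\theta V/2 .
\]

\emph{Conditions.} Fix $(P,v)$ with $w=w(P,v)>0$, and put $m=s\mu w$. Expand the coefficients of $Q$ in $T=z-z(P)$. With new variables $E_0,\dots,E_{s-1}$, substitute
\[
Y_{i,0}=v_i+E_i-\sum_{j=1}^d\frac{(-T)^j}{j!}Y_{i,j}.
\]
Require the coefficient of $T^aE^{\mathbf e}Y^{\mathbf k}$ to vanish whenever $a+(d+1)|\mathbf e|<m$. If $f|_P=v$, then by Lemma~\ref{lem:deriv}(b) each $E_i$ takes a value divisible by $T^{d+1}$. Hence $Q[f]$ vanishes to order at least $m$ at $P$.

The substitution raises the weight only together with the power of $T$. So a term $T^aE^{\mathbf e}Y^{\mathbf k}$ can occur only if $Y^{\mathbf k}$ has weight at most $W+a$. There are $m$ choices for $a$. There are at most $\binom{s+\lfloor m/d\rfloor}{s}\le(ed(1+w))^s$ choices for $\mathbf e$. By~\eqref{eq:growth}, the number of linear conditions for $(P,v)$ is at most
\[
s\mu w\,V\bigl(e^2d(1+w)e^w\bigr)^s\le U\cdot\frac{2}{\theta du}\left(\frac{8(1+w)^2e^w}{\Lambda d}\right)^s .
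\]
By~\eqref{eq:budget}, each place accounts for at most $U/(pu)$ conditions. There are fewer than $pu$ places, so a nonzero $Q$ exists, and linear algebra finds it.

\emph{Vanishing.} By Lemma~\ref{lem:deriv}(a), the pole divisor of $Q[f]$ has degree at most
\[
\Bigl((W+1)+2W+s\mu\bigl(\Lambda+(1+\theta)h_d\bigr)c\Bigr)u .
\]
This is at most $s\mu$ times the right side of~\eqref{eq:score}. The number of zeros of $Q[f]$ is at least $s\mu$ times the left side. So~\eqref{eq:score} forces $Q[f]=0$.
\end{proof}

\subsection{Root-finding step}\label{sec:root}

The equation $Q[f]=0$ can have exponentially many solutions in $\cL(cZ_\infty)$. For example, $Df=0$ holds for every $p$th power. We now choose $\cM$ so that few solutions remain.

\begin{theorem}\label{thm:root}
Fix $p$, $r$, an integer $3\le c\le p$, a degree bound $\Delta_0$, and $2/p\le\xi\le1/10$. For all large $u$ there is a set $\cM\subseteq\cL(cZ_\infty)$ of size at least $q^{(1-4\xi)(c-2)u}$, with a polynomial-time construction and encoder, that has the following property.

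Suppose $s-1\le\xi r$ and $d+1\le\xi p$. Let $Q\in F[Y_{i,j}:i<s,\ j\le d]$ be nonzero, of degree at most $\Delta_0$, with coefficients having $O(u)$ poles. Then $O(1)$ functions $f\in\cM$ satisfy $Q[f]=0$, and they can be found in polynomial time.
\end{theorem}

Put $J=|\Omega|=rp$ and $\nu=\lfloor2\xi J\rfloor$. We first show that one equation forces a relation among any $\nu+1$ of the $J$ variables.

\begin{lemma}\label{lem:elim}
There is $\Delta=\Delta(p,r,\Delta_0)$ with the following property. For $Q$ as in Theorem~\ref{thm:root} and every $I\subseteq\Omega$ of size $\nu+1$, one can compute in polynomial time a nonzero $R_I\in F[Y_\iota:\iota\in I]$ of degree less than $\Delta$ such that $Q[f]=0$ implies $R_I[f]=0$.
\end{lemma}

\begin{proof}
Extend $D$ and $\sigma$ to $F[Y]$ by $DY_{i,j}=Y_{i,j+1}$ and $\sigma Y_{i,j}=Y_{i+1,j}$. Here $Y_{i,p}=0$, and $i$ is taken modulo $r$. Both operators commute with the substitution $Q\mapsto Q[f]$. We use induction on $\deg Q$. If $Q$ is constant there are no solutions, and we take $R_I=1$.

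Suppose that $Q$ is nonconstant and all its partial derivatives vanish. Then $Q\in F[Y^p]$. Since $1,z,\dots,z^{p-1}$ is a basis of $F$ over $F^p$, we can write $Q=\sum_{k<p}z^kQ_k^p$. If $Q[f]=0$, then $Q_k[f]=0$ for every $k$. Apply the induction hypothesis to a nonzero $Q_k$.

Otherwise, let $(i_0,j_0)$ be the lexicographically largest index for which $S=\partial Q/\partial Y_{i_0,j_0}$ is nonzero. By induction, some relation holds for all $f$ with $S[f]=0$. We will find a relation for the solutions with $S[f]\ne0$, and take $R_I$ to be the product of the two.

Let $\cO_k$ be the $F$-algebra generated by the variables lexicographically smaller than $(i_0,j_0+k)$, together with the $p$th powers of the $Y_{i,j}$ with $i<s$ and $j\le d$. Then $Q,S\in\cO_1$ and $D\cO_k\subseteq\cO_{k+1}$. The chain rule and induction on $k$ give
\[
D^kQ\in S\,Y_{i_0,j_0+k}+\cO_k\qquad(1\le k<p-j_0).
\]
Call $(i,j)$ \emph{free} if $i<s-1$ or $j\le d$. There are at most $(s-1)p+(d+1)r\le 2\xi J$ free indices, hence at most $\nu$. If $(i,j)$ is not free, then $i\ge i_0$ and $j>j_0$, and
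\[
\sigma^{i-i_0}D^{j-j_0}Q=(\sigma^{i-i_0}S)\,Y_{i,j}+A .
\]
Every variable in $A$ is free or lexicographically smaller than $(i,j)$. The polynomial $\sigma^{i-i_0}S$ involves only free variables, and it is nonzero at $f$ when $S[f]\ne0$.

Solve these equations in lexicographic order. We obtain polynomials $G$ and $A_\iota$ $(\iota\in\Omega)$ in the free variables, of degree at most some $\Delta_1(p,r,\Delta_0)\ge 1$, such that
\[
G[f]\ne0\qquad\text{and}\qquad Y_\iota[f]=A_\iota[f]/G[f]
\]
for every solution $f$ with $S[f]\neq0$. Let $k=((\nu+1)\Delta_1)^\nu$. Consider the $(k+1)^{\nu+1}$ polynomials $\prod_{\iota\in I}A_\iota^{b_\iota}G^{k-b_\iota}$ with $0\le b_\iota\le k$. They have degree at most $(\nu+1)k\Delta_1$ in at most $\nu$ variables. So they lie in a space of dimension at most $((\nu+1)\Delta_1)^\nu(k+1)^\nu<(k+1)^{\nu+1}$. A linear dependence among them is the required relation.

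The computation uses $O(1)$ operations on elements of $F$ with $O(u)$ poles.
\end{proof}

Let $\K$ be a finite field. Call $V\subseteq\K^J$ \emph{thin} if it is the common zero set of nonzero polynomials $\bar R_I\in\K[Y_\iota:\iota\in I]$ of degree less than $\Delta$, one for each $I\subseteq\Omega$ of size $\nu+1$. Put $J_1=J-\nu-2$. Since $\xi J\ge2$, we have $J_1\ge(1-3\xi)J\ge\nu+2$. Put $t=(2\Delta)^J+1$.

\begin{lemma}\label{lem:evasive}
If $|\K|\ge t$, then in time polynomial in $|\K|$ one can find a map $\psi:\K^{J_1}\to\K^{\nu+2}$ whose graph meets every thin set in fewer than $t$ points.
\end{lemma}
\begin{proof}
Fix a monomial order. The functions on a thin set $V$ are spanned by the monomials that have all exponents below $|\K|$ and are not divisible by the leading monomial of any $\bar R_I$. Such a monomial has at most $\nu$ exponents that are $\Delta$ or more. Hence $|V|\le(2\Delta)^J|\K|^\nu\le|\K|^{\nu+1}$. Counting coefficients shows that there are at most $|\K|^{t-1}$ thin sets.

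Identify $\K^{J_1}$ with an extension field of $\K$. Let $\psi$ be a random polynomial of degree less than $t$ over this field, followed by projection to $\nu+2$ coordinates. The values of $\psi$ are uniform and $t$-wise independent. So its graph contains $t$ points of a given $V$ with probability at most $(|V|/|\K|^{\nu+2})^t\le|\K|^{-t}$. Some choice therefore works for all thin sets. There are polynomially many choices and polynomially many thin sets, so exhaustive search finds one.
\end{proof}

We join many such graphs by a folded Reed--Solomon code.

\begin{fact}[\cite{GR08,GW13,KRSW23}]\label{fact:frs}
For all $t$ and $\xi>0$, and all sufficiently large $m_0$, the following holds for every field $\K_0$ and every $N$ with $Nm_0<|\K_0|$ that is large enough. There is an explicit $m_0$-folded Reed--Solomon code in $(\K_0^{m_0})^N$, of rate at least $1-\xi$, such that any product of $N$ sets of size at most $t$ contains $O_{t,\xi}(1)$ codewords. They can be found deterministically in time polynomial in $|\K_0|$.
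\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:root}]
Take $m_0$ in Fact~\ref{fact:frs} to be a power of two. Let $a$ be the least power of two with $a\ge4m_0\log_q u$. Let $\K=\F_{q^a}$, which has polynomial size, and let $N=\lfloor(c-2)u/(Ja)\rfloor$.

By the Hasse--Weil bound, $F$ has at least $4u$ places of degree $a$ when $u$ is large. At most $2u$ of them are zeros or poles of $z$. Each of the others has a $\sigma$-orbit of size $r$. Indeed, its stabilizer is a $p$-group, which acts trivially on a residue field of degree $a$, and the place is unramified. Since $Nr\le u$, we can choose such places $P_1,\dots,P_N$ in distinct orbits. Identify their residue fields with $\K$, and define
\[
\mathrm{jet}_l(f)=\bigl((D^j\sigma^if)(P_l)\bigr)_{(i,j)\in\Omega}\in\K^J .
\]
At each place in these orbits $dz$ has valuation zero. So the derivatives of order less than $p$ there determine, and are determined by, the residue of $f$ modulo the $p$th power of the place. These $p$th powers have total degree $NJa\le(c-2)u$, and $2u>2g-2$. By Riemann--Roch, the map $(\mathrm{jet}_l)_{l\le N}:\cL(cZ_\infty)\to(\K^J)^N$ is onto. Fix a right inverse.

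Identify $\K^{J_1}$ with $\K_0^{m_0}$, where $|\K_0|=q^{aJ_1/m_0}\ge u^4$. For each codeword $(y_1,\dots,y_N)$ of the code in Fact~\ref{fact:frs}, use the right inverse to obtain $f$ with $\mathrm{jet}_l(f)=(y_l,\psi(y_l))$ for all $l$. These functions form $\cM$. For large $u$,
\[
\log_q|\cM|\ge(1-\xi)NJ_1a\ge(1-4\xi)(c-2)u .
\]

Given $Q$, compute the relations $R_I$ of Lemma~\ref{lem:elim}. For each $l$, divide $R_I$ by a coefficient of least valuation at $P_l$, and reduce modulo $P_l$. The reduced polynomials are nonzero, so they define a thin set $V_l$. It contains $\mathrm{jet}_l(f)$ for every $f\in\cM$ with $Q[f]=0$. By Lemma~\ref{lem:evasive} this leaves fewer than $t$ possibilities for $y_l$, which we list by enumeration. Fact~\ref{fact:frs} then gives $O(1)$ candidates for $f$, and we test each one.
\end{proof}

\section{Soft Decoding of the Outer Codes}\label{sec:soft}

\subsection{Unfolded codes over a large field}

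\begin{theorem}\label{thm:half}
Let $0<\xi<1/2$, let $p$ be a sufficiently large prime in terms of $\xi$, and let $\xi<\kappa<1$. For every large $j$ there is an explicit code in $\F_q^n$, with $n=(p-1)p^j$ and rate at least $\kappa-\xi$, that has the following property. Given functions $\pi_1,\dots,\pi_n:\F_q\to[0,1]$, each summing to at most $1$, one can list in polynomial time $O(1)$ codewords that include every codeword $(v_1,\dots,v_n)$ with
\[
\frac1n\sum_{i=1}^n\max\bigl\{0,\ \log_p(p\,\pi_i(v_i))\bigr\}\ge\kappa .
\]
\end{theorem}

If $\pi_i$ is uniform on a list of size $q^{1-\tau}$, a symbol in that list scores $\max\{0,2\tau-1\}$.

\begin{proof}
Use the fields of Fact~\ref{fact:tower}(a), with $r=s=1$. Put $\zeta=\xi/8$, $c=\lfloor(\kappa-3\zeta)(p-1)\rfloor$ and $d=\lfloor\zeta p\rfloor-1$. Take the unfolded code on the set $\cM$ of Theorem~\ref{thm:root}, with $\zeta$ in place of $\xi$ and $\Delta_0=2p^3$. Evaluation is injective because $cu<n$. For large $p$ the rate is at least $(1-4\zeta)(\kappa-4\zeta)\ge\kappa-\xi$.

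Apply Lemma~\ref{lem:interp} with $\Lambda=1$, $\theta=\zeta$ and
\[
w(P,v)=\max\bigl\{0,\ \lfloor\ln(p\,\pi_P(v))-3\ln\ln p\rfloor\bigr\}.
\]
The left side of~\eqref{eq:budget} is at most $8(1+\ln p)^2p/(d\ln^3p)$, which tends to $0$ as $p\to\infty$. The right side tends to $\zeta^2/2$. So~\eqref{eq:budget} holds for large $p$.

For a codeword as in the statement, the left side of~\eqref{eq:score} is at least $n(\kappa\ln p-3\ln\ln p-1)$. Since $h_d\le1+\ln p$, the right side is at most $n((\kappa-2\zeta)\ln p+4)$. So~\eqref{eq:score} holds for large $p$, and Theorem~\ref{thm:root} finds the codeword.
\end{proof}

\subsection{Folded codes of low rate}

In the last proof the derivatives let us handle lists of size up to about $p=\sqrt q$. When $c$ is an absolute constant, we can also afford exponents of the $Y_{i,0}$ that are larger by a factor of about $p$. The two gains multiply. Together they handle lists that fill a constant fraction of $\F_q$.

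\begin{theorem}\label{thm:low}
There is an absolute constant $\eta_0>0$ for which the following holds. Let $0<\eta\le\eta_0$, let $p\in[2^{14}/\eta,\,2^{15}/\eta]$ be prime, and fix $b_1$. Take any sufficiently large field in Fact~\ref{fact:tower}(b), and let $n=|\cP|$. Let $b$ be even with $2\log(2p)\le b\le b_1$, let $M$ satisfy $n/4\le Mb\le n/2$, and put $\Sigma=\F_q^b$.

There is an explicit code in $\Sigma^M$ of rate at least $2^{-16}\eta$ with the following property. Suppose that $a_1,\dots,a_M:\Sigma\to(-\infty,1]$ satisfy
\begin{equation}\label{eq:tail}
\bigl|\{v: a_i(v)\ge2^j\eta\}\bigr|\le\max\bigl\{2^b,\ |\Sigma|\,2^{-100\cdot2^jb}\bigr\}
\qquad\text{for all $i$ and all $j\ge0$.}
\end{equation}
Then one can list in polynomial time $O(1)$ codewords that include every codeword $(v_1,\dots,v_M)$ with $\frac1M\sum_ia_i(v_i)\ge2\eta$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:aut}, choose $\sigma$ of a fixed order $r\ge20b_1$. Take $\cM$ from Theorem~\ref{thm:root} with $c=3$, $\xi=1/10$ and $\Delta_0=4b_1p^3$. The orbits contain $(n/r)\lfloor r/b\rfloor\ge M$ disjoint blocks, and we take the folded code on $M$ of them. Evaluation is injective because $3u<n/4$. The rate is at least $0.6u/(Mb)\ge0.6/p\ge2^{-16}\eta$.

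\emph{Step 1: lists for windows.} Let $\log(2p)\le s\le2b$ and $2^9/p\le\alpha\le1$. Suppose that each $P\in\cP$ has a list in $\F_q^s$ of size at most $(\alpha p/2^9)^{2s}$. We claim that we can find all $f\in\cM$ whose window lies in the list at $\alpha n$ or more places.

Put $d=\Lambda=\lfloor\alpha p/16\rfloor$ and $\theta=1$. Let $w$ be $1$ on the lists and $0$ elsewhere. Since $d\ge\alpha p/32$, each list has size at most $(d/16)^{2s}$. So the left side of~\eqref{eq:budget} is at most $(32e/256)^s\le2^{-s}\le1/(2p)$. The right side of~\eqref{eq:score} is at most $13du<\alpha n$. Lemma~\ref{lem:interp} and Theorem~\ref{thm:root} prove the claim.

\emph{Step 2: lists for blocks.} Let $2^{13}/p\le\alpha\le1$, and let $S_1,\dots,S_M\subseteq\Sigma$. We can find all codewords with $v_i\in S_i$ for at least $\alpha M$ indices $i$, in each of two cases.
\begin{enumerate}
\item[(i)] $|S_i|\le2^b$ for all $i$. Use $s=b/2$. Each block contains the $b/2$ windows that start in its first half. Give each of these the projection of $S_i$ as its list. A codeword as above matches at least $\alpha n/8$ windows, and $2^b\le(\alpha p/2^{12})^{2s}$. Apply Step 1 with $\alpha/8$.
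\item[(ii)] $|S_i|\le|\Sigma|(\alpha/2^{11})^{4b}$ for all $i$. Use $s=2b$. Each block is contained in the $b$ windows that start at its first place or at one of the $b-1$ places before it. Give each of these the list of all vectors whose restriction to the block lies in $S_i$. This list has size $q^b|S_i|\le(\alpha p/2^{11})^{2s}$. A codeword as above matches at least $\alpha n/4$ windows. Apply Step 1 with $\alpha/4$.
\end{enumerate}
In both cases different blocks use different starting places, and the remaining places get empty lists.

\emph{Step 3: choosing a threshold.} Let $j^*$ be the least integer with $100\cdot2^{j^*}\ge\log q$. Fix a codeword of average score at least $2\eta$. Let $\beta_j$ be the fraction of indices $i$ with $a_i(v_i)\ge2^j\eta$. Since scores are at most $1$,
\[
2\eta\le\eta+\sum_{0\le j<j^*}2^{j+1}\eta\,\beta_j+\beta_{j^*}.
\]
Hence either $\beta_{j^*}\ge\eta/2$, or $\beta_j\ge2^{-2j-3}$ for some $j<j^*$. The decoder tries every $j\le j^*$ with the lists $S_i=\{v:a_i(v)\ge2^j\eta\}$.

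For $j=j^*$, the lists have size at most $2^b$ by~\eqref{eq:tail}. Case (i) applies with $\alpha=\eta/2\ge2^{13}/p$.

For $j<j^*$, put $\alpha=2^{-2j-3}$. Since $2^j<\log q$, taking $\eta_0$ small ensures that $\alpha\ge2^{13}/p$ and $2^{8j+57}\le q$. Also $100\cdot2^j\ge8j+56$. So both terms in~\eqref{eq:tail} are at most $|\Sigma|2^{-(8j+56)b}=|\Sigma|(\alpha/2^{11})^{4b}$, and case (ii) applies.
\end{proof}

\section{Binary Codes}\label{sec:binary}

\subsection{The inner code}

The inner code has constant size, so it is constructed and decoded by exhaustive search.

\begin{lemma}\label{lem:inner}
Let $\xi>0$ and $B\ge3$. Let $\Sigma_1,\dots,\Sigma_K$ be sets of size at least $2$ with $\prod_j|\Sigma_j|\le2^B$. There is an injection $\varphi:\Sigma_1\times\dots\times\Sigma_K\to\{0,1\}^B$ with the following property. Fix $j$, symbols $v_{j+1},\dots,v_K$, and a Hamming ball $\mathcal B$, and put $\mu=|\Sigma_1|\cdots|\Sigma_j|\,|\mathcal B|\,2^{-B}$. Then the number of tuples $(v_1,\dots,v_j)$ with $\varphi(v_1,\dots,v_K)\in\mathcal B$ is at most $\max\{4B,6\mu\}$. If $\mu\le2^{-\xi B}$, it is also at most $4/\xi$.
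\end{lemma}
\begin{proof}
For a random injection, this number is at least $t$ with probability at most $\mu^t/t!\le(e\mu/t)^t$. That probability is at most $2^{-4B}$ if $t>\max\{4B,6\mu\}$. It is also at most $2^{-4B}$ if $\mu\le2^{-\xi B}$ and $t>4/\xi$. There are at most $2^B$ choices of $(j,v_{j+1},\dots,v_K)$ and $(B+1)2^B$ balls. A union bound finishes the proof.
\end{proof}

Recall that a ball of relative radius $e\le1/2$ in $\{0,1\}^B$ has at most $2^{H(e)B}$ points. Below, $y_i$ is the $i$th block of the received word, and $\mathrm{dist}$ is relative Hamming distance. The decoders end by discarding all candidates farther than $\rho$ from the received word.

\subsection{Twice the Zyablov bound}

\begin{proof}[Proof of Theorem~\ref{thm:double}]
Let $\omega\in(\rho,1/2)$ maximize $(1-H(\omega))(1-\rho/\omega)$, and put $x=1-H(\omega)$. We first check that
\begin{equation}\label{eq:chord}
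x\le\omega H'(\omega).
\end{equation}
At the maximum, $x=\omega H'(\omega)(\omega-\rho)/\rho$, which gives~\eqref{eq:chord} if $\omega\le2\rho$. Otherwise $\omega>0.16$. The function $\omega H'(\omega)+H(\omega)-1$ is concave, is positive at $0.16$, and vanishes at $1/2$. This gives~\eqref{eq:chord} again. By concavity of $H$ we have $\omega H'(\omega)\le H(\omega)=1-x$, so $2x\le1$.

Fix a small $\xi>0$. Concatenate the code of Theorem~\ref{thm:half}, for $\kappa=1-\rho/\omega-\xi$, with the inner code $\varphi:\F_q\to\{0,1\}^B$ of Lemma~\ref{lem:inner}, where $B=\lceil(\log q)/(2x)\rceil$. In this proof $o(1)$ refers to $p\to\infty$. The rate is at least $(1-\rho/\omega-2\xi)(2x-o(1))$. This exceeds $R$ when $\xi$ is small and $p$ is large.

For $v\in\F_q$, let $N_i(v)$ be the number of symbols whose encoding is at least as close to $y_i$ as $\varphi(v)$ is. Set $\pi_i(v)=1/((B+1)N_i(v))$. The symbols at any one distance have total weight at most $1/(B+1)$, so $\pi_i$ sums to at most $1$.

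Let $e=\mathrm{dist}(\varphi(v),y_i)$. If $e\le\omega$, then $N_i(v)\le\max\{4B,\ 6q\,2^{-(1-H(e))B}\}$. Since $B\ge(\log p)/x$,
\[
\log_p(p\,\pi_i(v))\ge\min\Bigl\{1,\ \frac{1-H(e)}{x}-1\Bigr\}-o(1)
\ge\min\Bigl\{1,\ \frac{H'(\omega)(\omega-e)}{x}\Bigr\}-o(1)
\ge1-\frac e\omega-o(1).
\]
The second step uses concavity of $H$, and the third uses~\eqref{eq:chord}. If $e>\omega$, then $1-e/\omega$ is negative. So the score of $v$ in Theorem~\ref{thm:half} is at least $1-e/\omega-o(1)$ in all cases. A codeword within distance $\rho$ therefore has average score at least $1-\rho/\omega-o(1)\ge\kappa$, and it is listed.
\end{proof}

\subsection{Beyond the Blokh--Zyablov bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use one \emph{top} outer code from Theorem~\ref{thm:low} and many \emph{lower} outer codes from Theorem~\ref{thm:half}. They encode independent messages.

\emph{Parameters.} Let $\bar\rho=(\rho+1/2)/2$ and $\lambda=H'(\bar\rho)>0$. For a small $\eta$, take $p$ and $q$ as in Theorem~\ref{thm:low}, and put
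\[
\omega_0=\rho+2\eta,\qquad x_0=1-H(\omega_0),\qquad \gamma=4\eta^2H'(\rho)/\rho .
\]
Choose $\eta\le\min\{\eta_0,1/\lambda\}$ so small that
\begin{equation}\label{eq:eta}
\omega_0\le\bar\rho,\qquad \lambda\eta\log q\le H(\rho),\qquad 2^{-22}\lambda\eta^2\log(1/\eta)\ge2\gamma .
\end{equation}
The interval $[x_0,1-H(\rho)]$ has length at most $2\eta H'(\rho)$, and on it $1-\rho/\omega(x)\le2\eta/\rho$. Hence
\[
\int_0^{x_0}\Bigl(1-\frac\rho{\omega(x)}\Bigr)dx\ge\RBZ(\rho)-\gamma .
\]
By continuity, we can choose $0<\xi<1/2$ so that $1-\rho/\omega(x_0+\xi)>2\xi$ and
\begin{equation}\label{eq:xi}
\int_0^{x_0}\Bigl(1-\frac\rho{\omega(x+\xi)}-2\xi\Bigr)dx\ge\RBZ(\rho)-\frac{5\gamma}4 .
\end{equation}
Next choose a prime $p'$ that is large enough for Theorem~\ref{thm:half} with this $\xi$ and satisfies $\log_{p'}(4/\xi)\le\xi$. Put $q'=p'^2$. Finally choose a sufficiently large even $b_0$, and put $b_1=b_0p'$.

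\emph{Matching the lengths.} Take a large field in Fact~\ref{fact:tower}(b) over $\F_q$, with $n=|\cP|$. Let $M$ be the largest number of the form $(p'-1)p'^j$ with $2b_0M\le n$. Let $b$ be the largest even integer with $2bM\le n$. Then $b_0\le b\le b_1$ and $n/4\le Mb\le n/2$. So Theorems~\ref{thm:half} and~\ref{thm:low} both supply codes of length $M$. Put
\[
B=\Bigl\lceil\frac{101\,b}{\lambda\eta}\Bigr\rceil\le\frac{102\,b}{\lambda\eta},\qquad
\delta=\frac{\log q'}{B},\qquad K=\Bigl\lfloor\frac{x_0}{\delta}\Bigr\rfloor .
\]
These take only finitely many values as the field varies. Since $b_0$ is large, we may assume that $4B\le2^b$ and that $\delta$ is as small as we wish.

\emph{The code.} For $1\le j\le K$, put $\omega_j=\omega(j\delta+\xi)$. Let $C_j\subseteq\F_{q'}^M$ be the code of Theorem~\ref{thm:half} with $\kappa_j=1-\rho/\omega_j-\xi>\xi$. Let $C_{K+1}\subseteq\Sigma^M$, with $\Sigma=\F_q^b$, be the code of Theorem~\ref{thm:low}. By~\eqref{eq:eta},
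\[
K\log q'+b\log q\le x_0B+H(\rho)B\le B .
\]
So Lemma~\ref{lem:inner} gives an inner code $\varphi:\F_{q'}^K\times\Sigma\to\{0,1\}^B$. The $i$th block of a binary codeword is $\varphi$ applied to the $i$th symbols of the $K+1$ outer codewords.

\emph{Rate.} The lower codes contribute at least $\delta\sum_{j=1}^K(1-\rho/\omega_j-2\xi)$. This is a Riemann sum for the integral in~\eqref{eq:xi}, so for small $\delta$ it is at least $\RBZ(\rho)-3\gamma/2$. Since $\log q\ge2\log(1/\eta)$, the top code contributes at least
\[
2^{-16}\eta\cdot\frac{b\log q}{B}\ge2^{-22}\lambda\eta^2\log(1/\eta)\ge2\gamma .
\]
The total rate is at least $R=\RBZ(\rho)+\gamma/2$.

\emph{Decoding the top code.} Fix a binary codeword within distance $\rho$ of the received word. Let $e_i$ be its fraction of errors in block $i$, so that the $e_i$ have average at most $\rho$. For $v\in\Sigma$, define
\[
a_i(v)=\omega_0-\min_{v'\in\F_{q'}^K}\mathrm{dist}\bigl(\varphi(v',v),y_i\bigr).
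\]
The true top symbol scores at least $\omega_0-e_i$. So the true top codeword has average score at least $2\eta$.

We verify~\eqref{eq:tail}. Let $\vartheta=2^j\eta$. If $\vartheta>\omega_0$, no symbol scores $\vartheta$ or more. Otherwise each such symbol extends to a tuple whose image lies in the ball of radius $\omega_0-\vartheta$ around $y_i$. By concavity, $1-H(\omega_0-\vartheta)\ge x_0+\lambda\vartheta$. Since $q'^K\le2^{x_0B}$, Lemma~\ref{lem:inner} applies with
\[
\mu\le|\Sigma|\,2^{-\lambda\vartheta B}\le|\Sigma|\,2^{-101\cdot2^jb}.
\]
The number of such symbols is at most $\max\{4B,6\mu\}$, which gives~\eqref{eq:tail}. Theorem~\ref{thm:low} now produces $O(1)$ candidates that include the true top codeword.

\emph{Decoding the lower codes.} We proceed for $j=K,K-1,\dots,1$, branching over all candidates found so far. Suppose that the current branch has the true codewords of $C_{j+1},\dots,C_{K+1}$. In block $i$, list the symbols $v_j$ that extend, together with the known higher symbols, to a tuple whose image is within distance $\omega_j$ of $y_i$. Here Lemma~\ref{lem:inner} applies with $\mu\le2^{j\delta B}2^{-(j\delta+\xi)B}=2^{-\xi B}$. So the list has size at most $4/\xi$. Give each of its members weight $\pi_i=\xi/4$.

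By Markov's inequality, $e_i\le\omega_j$ for a fraction at least $1-\rho/\omega_j$ of the blocks. In these blocks the true symbol is listed, and it scores $\log_{p'}(p'\xi/4)\ge1-\xi$. The true codeword of $C_j$ therefore has average score at least $\kappa_j$, and Theorem~\ref{thm:half} lists it.

There are $O(1)$ stages, each with $O(1)$ branches. So the decoder runs in polynomial time and outputs $O(1)$ codewords, including the one we fixed.
\end{proof}

\section{Concluding Remarks}

The gap to capacity is still large. It would close if Theorem~\ref{thm:half} held with $q$ in place of $p=\sqrt q$ in the score. The square root enters because each derivative adds poles in proportion to the genus, and the Drinfeld--Vl\u{a}du\c{t} bound limits the ratio of points to genus.

The following example suggests that the loss is not an artifact of our counting. Suppose that $m$ divides $q-1$ and $2m\le c$. The $m$th powers of the functions in $\cL(2Z_\infty)$ are exponentially many elements of $\cL(cZ_\infty)$, and all their values on $\cP$ lie in a set of size $1+(q-1)/m$. At constant rate $m$ can be of order $p$, and then this set has size $O(\sqrt q)$. Going further seems to require an interpolation step that makes use of the subcode $\cM$.

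Two more modest questions also remain. The first is whether the same rates can be attained by binary linear codes. Our root-finding step needs the characteristic to exceed the order of the equation, so it does not apply in characteristic two. The second is whether the margin in Theorem~\ref{thm:main} can be made sizeable at every radius.

\end{document}
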